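# $p$-permutation equivalence of blocks: finiteness, and separation from splendid Rickard equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the blocks of finite groups with a given defect group fall into finitely many $p$-permutation equivalence classes. This is the Grothendieck-group form of Puig's finiteness conjecture. The proof is effective and does not use the classification of finite simple groups. We also construct two blocks that are $p$-permutation equivalent but not splendidly Rickard equivalent, answering a question recorded by Mazza and Miller.

## 1. Introduction

Let $k=\overline{\mathbb F}_p$. For finite groups $G,H$, let $T^\Delta(G,H)$ be the split Grothendieck group of $p$-permutation $(kG,kH)$-bimodules that are projective on each side. Equivalently, their indecomposable summands have twisted diagonal vertices
$$\Delta(U,\lambda,V)=\{(\lambda(v),v):v\in V\},\qquad \lambda:V\xrightarrow{\sim}U.$$
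A *$p$-permutation equivalence* [BX, BP2] between block idempotents $b\in kG$ and $b'\in kH$ is an element $\gamma=b\gamma b'\in T^\Delta(G,H)$ such that
$$\gamma\gamma^\circ=[kGb],\qquad \gamma^\circ\gamma=[kHb'].$$
Here products are tensor products and $\circ$ is duality. A *splendid Rickard complex* is a bounded complex of such bimodules satisfying the same equations up to homotopy. One has

> source algebra equivalence ⇒ splendid Rickard equivalence ⇒ $p$-permutation equivalence ⇒ isotypy.

### Finiteness

Puig's conjecture predicts finitely many source algebra classes of blocks with a given defect group. It is known for cyclic defect groups (Linckelmann), Klein four defect groups (Craven–Eaton–Kessar–Linckelmann), and certain families of groups; see [R1] for a recent account. For arbitrary defect groups, the best results I know are the following.

* Brauer [Br] proved that there are finitely many systems of generalized decomposition numbers, up to a choice of basic sets.
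* Bouc and Yılmaz [BY, Theorem 10.6] proved finiteness up to *functorial equivalence* over an algebraically closed field $\mathbb F$ of characteristic $0$. This gives an invertible element of $\mathbb F\otimes T^\Delta$, which need not be integral or orthogonal.
* A proof of Donovan's conjecture, that is, finiteness up to Morita equivalence, has recently been claimed by OpenAI, as reported in [R2]. We do not use it.

These results do not give finiteness for $p$-permutation equivalence. Indeed, neither isotypic blocks [Mc2] nor Morita equivalent blocks [H] need be $p$-permutation equivalent.

**Theorem A.** *Let $D$ be a group of order $p^d$. The blocks of finite groups with defect group isomorphic to $D$ fall into at most $2^{p^{16d^2}}$ classes under $p$-permutation equivalence.*

In particular, the Bouc–Yılmaz theorem holds over $\mathbb Z$, and hence over every commutative ring.

For a power $q$ of $p$, let $b^{(q)}$ be the block obtained by raising the coefficients of $b$ to the $q$-th power. Kessar [K] showed that $b$ and $b^{(q)}$ are isotypic. McHugh [Mc2] showed that they need not be $p$-permutation equivalent.

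**Corollary.** (a) *Let $\mathcal F$ be the fusion system of $b$. If $q\equiv1 \pmod{|\mathrm{Aut}_{\mathcal F}(P)|_{p'}}$ for all $P$, then $b$ and $b^{(q)}$ are $p$-permutation equivalent.*

(b) *For fixed $D$ and $q$, the blocks $b=b^{(q)}$ with defect group $D$ fall into finitely many $p$-permutation equivalence classes over $\mathbb F_q$.*

### Separation

Mazza and Miller [MM] ask whether $p$-permutation equivalent blocks are splendidly Rickard equivalent. They also ask whether every $p$-permutation equivalence is induced by a splendid Rickard complex, and note that no counterexample to either statement is known. Both answers are negative.

**Theorem B.** *There is a subgroup $G$ of index $3$ in $\mathrm{GL}_3(4)\times\mathrm{A\Gamma L}_1(8)$ with two Galois conjugate $2$-blocks that are $2$-permutation equivalent but not splendidly Rickard equivalent.*

Since $p$-permutation modules lift uniquely, both theorems also hold over a complete discrete valuation ring of characteristic $0$ with residue field $k$. We do not prove Puig's conjecture itself, and we do not decide whether the blocks in Theorem B are derived equivalent.

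### Method

We follow Boltje and Perepelitsky's study of orthogonal units in the bifree double Burnside ring [BP1]. They evaluate $\gamma\gamma^\circ=1$ on marks, where it becomes a sum of squares. Integrality and positivity then force finiteness, and the marks are supported on one orbit over each subgroup.

For Theorem A we apply integrality and positivity to the block itself. This leaves finitely many possibilities for a certain table of algebraic numbers. For two blocks with equal tables, we build an orthogonal element from marks supported on one orbit over each Brauer pair. These marks are closely related to McHugh's strong isotypies [Mc1].

Theorem B uses an analogue of the non-uniform units of Frobenius groups in [BP1, §4]. A fixed-point-free action allows marks at different subgroups to be chosen independently, while a complex must satisfy further relations. The obstruction is related to Miller's non-liftable units of trivial source rings [Mi]. The choice of $\mathrm{SL}_3$ was suggested by Park's examples of non-unique gluing [P].

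## 2. Preliminaries

We fix the usual identification used to define complex Brauer characters. Block idempotents are identified with their lifts to characteristic $0$, and functions on groups are extended linearly. We write $x_p,x_{p'}$ for the $p$-part and $p'$-part of $x$, and $c_g(x)={}^gx=gxg^{-1}$. For a function $f$, let $f^0$ agree with $f$ on $p$-regular elements and vanish elsewhere.

We use the theory of Brauer pairs and the following standard facts [L]. Let $f$ be a class function on a finite group $X$, and let $e$ be a sum of blocks of $X$.

* **(B1)** If $u$ is a $p$-element and $s\in C_X(u)$ is $p$-regular, then $f(use)=f(us\,\mathrm{br}_{\langle u\rangle}(e))$. This is Brauer's second main theorem.
* **(B2)** If $f(xe)=f(x)$ for all $x$, then the same holds for $f^0$.
* **(B3)** A block of defect at most $d$ has at most $p^{2d}$ irreducible characters $\xi$ (Brauer–Feit). Each $p^d\xi^0$ is a virtual character, because the elementary divisors of the Cartan matrix divide $p^d$.

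Let $T(X)$ be the split Grothendieck group of $p$-permutation $kX$-modules. For such a module $M$ and a $p$-subgroup $R$, the *mark* $\chi_{M,R}$ is the character of the $p$-permutation lift of the Brauer quotient $M(R)$. It is a character of $N_X(R)/R$. Marks extend additively to $T(X)$, respect tensor products over $k$, and satisfy
$$\chi_R(z)=\chi_{R\langle z_p\rangle}(z_{p'})\qquad(z\in N_X(R)).\tag{1}$$
We write $\chi_\gamma=\chi_{\gamma,1}$.

**Lemma 2.1** (Boltje–Carman [BC]).
(a) *The maximal $R$ with $\chi_{\gamma,R}\ne0$ are the maximal vertices of the indecomposables occurring in $\gamma\in T(X)$. In particular, marks determine $\gamma$.*

(b) *Every conjugation-invariant family of virtual characters $\chi_R$ of $N_X(R)/R$ satisfying (1) consists of the marks of an element of $T(X)$. This also holds for families indexed only by the $R\neq1$.*

*Proof.* The map $M\mapsto M(R)$ is a bijection from the indecomposable $p$-permutation modules with vertex $R$ to the indecomposable projective $k[N_X(R)/R]$-modules. For such $M$, one has $M(S)=0$ unless $S$ is subconjugate to $R$. Linear independence of projective characters gives (a).

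For (b), choose $R$ of maximal order with $\chi_R\ne0$. By (1), $\chi_R$ vanishes on the $p$-singular elements of $N_X(R)/R$, so it is a virtual projective character. Subtract the marks of the corresponding combination of modules with vertex $R$, and repeat. ∎

We also need the product formula [BY, Proposition 2.5], which is the analogue of [BP1, Theorem 2.5]. Let $\gamma\in T^\Delta(G,H)$, and let $(x,z)$ normalize the $p$-subgroup $R=\Delta(U,\lambda,W)$ of $G\times G$. Then
$$\chi_{\gamma\gamma^\circ,R}(x,z)=\frac1{|H|}\sum_{V,\psi,y}\chi_{\gamma,\Delta(U,\lambda\psi,V)}(x,y)\,\overline{\chi_{\gamma,\Delta(W,\psi,V)}(z,y)}.\tag{2}$$
The sum is over $V\le H$, isomorphisms $\psi:V\to W$, and $y\in H$ such that $(z,y)$ normalizes $\Delta(W,\psi,V)$.

## 3. The table of a block

Let $b$ be a block of $kG$ with maximal Brauer pair $(D,e_D)$, subpairs $(P,e_P)$ and fusion system $\mathcal F$. Fix representatives $\mathcal R$ of the $\mathcal F$-isomorphism classes of subgroups, depending only on $\mathcal F$. Every $b$-Brauer pair is conjugate to $(P,e_P)$ for a unique $P\in\mathcal R$. For $P\in\mathcal R$ put
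$$C_P=C_G(P),\qquad I_P=N_G(P,e_P),\qquad E_P=\mathrm{Aut}_{\mathcal F}(P)\cong I_P/C_P,\qquad \Theta_P=\mathrm{Irr}(C_P,e_P).$$
Let $I_P^\alpha$ be the coset of $C_P$ inducing $\alpha\in E_P$. The defect of $e_P$ is at most that of $b$, so $|\Theta_P|\le|D|^2$.

### 3.1. Normalized extensions

Let $V_\theta$ afford $\theta\in\Theta_P$. Choosing intertwiners for coset representatives, extend the action of $C_P$ on $\bigoplus_\theta V_\theta$ to a map $\rho$ on $I_P$ such that
$$\rho(x)V_\theta=V_{\alpha\theta},\qquad \rho(cx)=\rho(c)\rho(x),\qquad\rho(xc)=\rho(x)\rho(c)$$
for $x\in I_P^\alpha$ and $c\in C_P$. By Schur's lemma,
$$\rho(x)\rho(y)=\kappa_P(\alpha,\beta)\rho(xy)\qquad(x\in I_P^\alpha,\ y\in I_P^\beta),$$
where $\kappa_P$ is a $2$-cocycle of $E_P$ with values in $(\mathbb C^\times)^{\Theta_P}$. If $\alpha\theta=\theta$, put $\theta_\alpha(x)=\mathrm{tr}(\rho(x)|V_\theta)$ for $x\in I_P^\alpha$.

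**Lemma 3.1.** *Let $n=|E_P|$. One can choose $\rho$ so that $\kappa_P^n=1$ and each $\theta_\alpha$ is an $n$-th root of unity times the restriction of an extension $\tilde\theta$ of $\theta$ to $\langle I_P^\alpha\rangle$.*

*Proof.* Start with any $\rho$, and put $w(\alpha)=\prod_{\delta\in E_P}\kappa_P(\alpha,\delta)$. The cocycle identity gives
$$\kappa_P(\alpha,\beta)^n\,w(\alpha\beta)=w(\alpha)\,{}^\alpha w(\beta).$$
Choose $r(\alpha)$ with $r(\alpha)^n=w(\alpha)$ and $r(1)=1$. Replacing $\rho(x)$ by $r(\alpha)^{-1}\rho(x)$ gives the first property.

Suppose $\alpha\theta=\theta$, and let $a$ be the order of $\alpha$. On $V_\theta$, the original operators $\rho(x)$ for $x\in I_P^\alpha$ are a fixed scalar $\lambda$ times those of an extension of $\theta$. For $y\in I_P^\delta$, computing $\rho(x)^a\rho(y)$ in two ways gives
$$\lambda^a=\prod_{i=0}^{a-1}\kappa_P(\alpha,\alpha^i\delta)_\theta.$$
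Multiplying over the cosets $\langle\alpha\rangle\delta$ gives $\lambda^n=w(\alpha)_\theta$. Hence $(\lambda/r(\alpha)_\theta)^n=1$. ∎

Fix such a choice. Let $\mathcal H(P,\alpha)$ be the space of $C_P$-conjugation invariant functions $f$ on $I_P^\alpha$ with $f(xe_P)=f(x)$. Its inner product is $|C_P|^{-1}\sum_x f_1(x)\overline{f_2(x)}$.

By Clifford theory for cyclic quotients, the $\theta_\alpha$ form an orthonormal basis. The analogous spaces for different blocks of $C_P$ are orthogonal. By (B2), $f\mapsto f^0$ is the orthogonal projection of $\mathcal H(P,\alpha)$ onto a subspace $\mathcal H^0(P,\alpha)$.

### 3.2. Decomposition maps on cosets

A *pointed element* of $I_P^\alpha$ is a pair $(x,\epsilon)$, where $x\in I_P^\alpha$ and $\epsilon$ is an $x$-stable block of $C_G(P\langle x_p\rangle)$ with $(P,e_P)\le(P\langle x_p\rangle,\epsilon)$. For $f\in\mathcal H(P,\alpha)$ we have
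$$f(x)=\sum_{\epsilon:\ (x,\epsilon)\text{ pointed}}f(x\epsilon).\tag{3}$$
This is (B1) for $C_P\langle x\rangle$. Blocks that are not $x$-stable contribute $f(x\epsilon)=f(\epsilon x\epsilon)=0$.

A *type* for $(P,\alpha)$ is a tuple $\sigma=(Q,\varphi,u,\beta)$ with $Q\in\mathcal R$, $\varphi\in\mathrm{Hom}_{\mathcal F}(P,Q)$, $u\in Q$, and $\beta\in E_Q$ of $p'$-order, such that
$$Q=\varphi(P)\langle u\rangle,\qquad\beta(u)=u,\qquad c_u\beta\varphi=\varphi\alpha.$$
The other entries determine $\beta$. The group $E_Q$ acts freely on the types with first entry $Q$. Fix orbit representatives $\Sigma(P,\alpha)$, depending only on $\mathcal F$. For each $\sigma\in\Sigma(P,\alpha)$, choose $g_\sigma\in G$ inducing $\varphi$ with ${}^{g_\sigma}(P,e_P)\le(Q,e_Q)$.

Given a pointed element $(x,\epsilon)$, choose $g$ conjugating $(P\langle x_p\rangle,\epsilon)$ to some $(Q,e_Q)$ with $Q\in\mathcal R$. Put $u={}^gx_p$ and $s={}^gx_{p'}$. Then $(Q,c_g|_P,u,c_s|_Q)$ is a type. Since $g$ is unique up to left multiplication by $I_Q$, exactly one $\sigma\in\Sigma(P,\alpha)$ arises in this way. We call it the type of $(x,\epsilon)$.

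The pointed elements of type $\sigma$ are exactly
$${}^{g^{-1}}(us,e_Q),\qquad g\in g_\sigma C_P,\quad s\in I_Q^\beta\ \ p\text{-regular}.$$
Such elements $s$ exist because $\beta$ has $p'$-order. Thus $\Sigma(P,\alpha)$ indexes the $C_P$-classes of pairs $(x_p,\epsilon)$. Define $d_\sigma:\mathcal H(P,\alpha)\to\mathcal H^0(Q,\beta)$ by
$$(d_\sigma f)(s)=f(g_\sigma^{-1}use_Qg_\sigma)\qquad(s\ \ p\text{-regular}).$$

**Lemma 3.2.** *The map $(d_\sigma):\mathcal H(P,\alpha)\to\bigoplus_{\sigma\in\Sigma(P,\alpha)}\mathcal H^0(Q,\beta)$ is a unitary isomorphism.*

*Proof.* Let $v$ run through representatives of the $C_P$-classes of $p$-parts of elements of $I_P^\alpha$. Put $C_v=C_G(P\langle v\rangle)$, the centralizer of $v$ in $C_P$. The elements of $I_P^\alpha$ with $p$-part $v$ are the $vs$, where $s$ runs through the set $S_v$ of $p$-regular elements in one coset of $C_v$. For any $C_P$-invariant function $f$ on $I_P^\alpha$, counting conjugates gives
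$$\frac1{|C_P|}\sum_x|f(x)|^2=\sum_v\frac1{|C_v|}\sum_{s\in S_v}|f(vs)|^2.\tag{4}$$
So $f\mapsto(f(v\,\cdot))_v$ is a unitary isomorphism from the space of all such $f$ onto the sum of the spaces of $C_v$-invariant functions on the sets $S_v$.

By (B2), each of the latter spaces splits orthogonally according to the $S_v$-stable blocks $\epsilon$ of $C_v$. The $\epsilon$-component of $f(v\,\cdot)$ is $s\mapsto f(vs\epsilon)$. By (B1), the projection $f\mapsto f(\cdot\,e_P)$ retains exactly the components with $(P,e_P)\le(P\langle v\rangle,\epsilon)$. These are indexed by $\Sigma(P,\alpha)$, and conjugation identifies them with the $d_\sigma f$. ∎

### 3.3. There are finitely many tables

Identify $D$ with a fixed abstract group, and number the elements of each $\Theta_P$. A *table* of $b$ consists of $\mathcal F$, the $E_P$-sets $\Theta_P$, the cocycles $\kappa_P$, and all the numbers
$$m=\langle d_\sigma\theta_\alpha,\psi_\beta\rangle.$$
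Here $\sigma=(Q,\varphi,u,\beta)\in\Sigma(P,\alpha)$, $\theta\in\Theta_P$ is $\alpha$-stable, and $\psi\in\Theta_Q$ is $\beta$-stable.

**Lemma 3.3.** *The number $|D|m$ is an algebraic integer in the $\ell$-th cyclotomic field, where $\ell=\mathrm{lcm}(|D|,|E_P|,|E_Q|)$. Every Galois conjugate of $m$ has absolute value at most $1$.*

*Proof.* Transport the objects attached to $P$ by $g_\sigma$, so that $g_\sigma$ can be omitted. Since $\psi_\beta^0$ belongs to $e_Q$, the other block components contribute nothing, and
$$m=\frac1{|C_Q|}\sum_{y\in I_Q^\beta}\theta_\alpha(uy)\overline{\psi_\beta^0(y)}.\tag{5}$$
Both $\theta_\alpha$ and $\psi_\beta$ have norm $1$, so (4) and Cauchy–Schwarz give $|m|\le1$. Their values are cyclotomic, and Galois automorphisms of cyclotomic fields commute with complex conjugation. Their Galois conjugates therefore also have norm $1$. The same argument bounds every conjugate of $m$.

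Choose a $p$-regular $s\in I_Q^\beta$ and put $L=C_Q\langle s\rangle$. Then $u$ centralizes $L$. The index $|L:C_Q|$ is the order of $\beta$, which is prime to $p$. So the block of $\tilde\psi$ has the same defect as $e_Q$, and $|D|\tilde\psi^0$ is a virtual character of $L$ by (B3).

For $\xi\in\mathrm{Irr}(L)$, the number
$$\frac1{|C_Q|}\sum_{y\in C_Qs}\tilde\theta(uy)\overline{\xi(y)}$$
is the trace of $(u\otimes1)(s\otimes s)$ on $(V_{\tilde\theta}\otimes V_\xi^*)^{C_Q}$. The two factors commute, and their orders divide $|D|$ and $|E_Q|$ respectively. The trace is therefore a sum of $\ell$-th roots of unity. Now apply (5) and Lemma 3.1. ∎

**Proposition 3.4.** *If $|D|=p^d$, there are at most $2^{p^{16d^2}}$ tables.*

*Proof.* For $d=0$ there is one table. Otherwise put $M=p^{d^2}\ge2$. Every subgroup of $D$ can be generated by $d$ elements. So $D$ has at most $M$ subgroups, each with at most $M$ homomorphisms to $D$.

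There are thus at most $2^{M^2}$ fusion systems. For each $P$, there are at most $M^{2+2M^3+M^4}\le2^{3M^5}$ choices for $|\Theta_P|$, the action and $\kappa_P$. There are at most $M^9$ entries $m$, indexed by $(P,\alpha,Q,\varphi,u,\theta,\psi)$.

Each $|D|m$ is an integer in a specified field of degree at most $M^3$, and all its conjugates lie in the square $[-M,M]^2$. Cut this square into $(3M)^2$ squares of side $2/3$. If corresponding conjugates of two such integers always lie in the same small square, their difference has norm less than $1$ in absolute value, so they are equal. Each entry therefore has at most $(3M)^{2M^3}\le2^{4M^4}$ possible values.

The total is at most $2^{M^2+3M^6+4M^{13}}\le2^{M^{16}}$. ∎

## 4. Proof of Theorem A

Theorem A follows from Proposition 3.4 and the next result.

**Proposition 4.1.** *Blocks $b$ of $kG$ and $b'$ of $kH$ with a common table are $p$-permutation equivalent.*

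*Proof.* Primes denote objects attached to $b'$.

**Step 1: the support.** A *link on $R$* is a triple $(R,e,e')$ that is $G\times H$-conjugate to $(\Delta P,e_P,e_P')$ for some $P\le D$. Since the fusion systems agree, we may take $P\in\mathcal R$, and then $P$ is unique. The stabilizer of this standard link is
$$Y_P=\bigcup_{\alpha\in E_P}I_P^\alpha\times I_P'^{\,\alpha}.$$
A link has a left and a right Brauer pair. We order links by inclusion of the subgroups $R$ and of both Brauer pairs. Two properties will be used.

* **(L1)** If $R\le S$, each link on $S$ contains a unique link on $R$. This follows from uniqueness of Brauer subpairs.
* **(L2)** The links with a given left $b$-Brauer pair form one $H$-orbit. The stabilizer in $H$ of a link on $\Delta(U,\psi,V)$ is $C_H(V)$. The symmetric statement holds on the other side. This follows because $Y_P$ projects onto both $I_P$ and $I_P'$.

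Since $\kappa_P=\kappa_P'$, the cocycles cancel on $\bigoplus_\theta V_\theta\otimes (V'_\theta)^*$, which is therefore a $\mathbb CY_P$-module. Its character on $I_P^\alpha\times I_P'^{\,\alpha}$ is
$$\mu_P(x,y)=\sum_{\alpha\theta=\theta}\theta_\alpha(x)\overline{\theta'_\alpha(y)}.$$
By conjugation we obtain a character $\mu_{\mathbf l}$ of the stabilizer of every link $\mathbf l$.

**Step 2: coherence.** Let $z$ stabilize a link $\mathbf l$ on $R$. We claim that
$$\mu_{\mathbf l}(z)=\sum_{\mathbf m}\mu_{\mathbf m}(z_{p'}),\tag{6}$$
where $\mathbf m$ runs through the $z$-stable links on $R\langle z_p\rangle$ containing $\mathbf l$. We may assume that $\mathbf l$ is standard and that $z=(x,y)\in I_P^\alpha\times I_P'^{\,\alpha}$.

Let $J$ denote the unitary maps $\theta'_\alpha\mapsto\theta_\alpha$ between corresponding spaces $\mathcal H'$ and $\mathcal H$. Equality of the tables says that $d_\sigma J=Jd_\sigma'$. By Lemma 3.2, $d_\sigma'(d_\tau')^*$ is zero if $\sigma\ne\tau$, and is the projection $\pi:f\mapsto f^0$ if $\sigma=\tau$. Hence $d_\sigma J(d'_\tau)^*$ is $0$ or $J\pi$ respectively. Comparing the kernel functions of these operators at $p$-regular $s,t$ gives
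$$\sum_\theta(d_\sigma\theta_\alpha)(s)\overline{(d'_\tau\theta'_\alpha)(t)}=\begin{cases}\mu_Q(s,t)&\text{if }\sigma=\tau=(Q,\varphi,u,\beta),\\0&\text{if }\sigma\ne\tau.\end{cases}\tag{7}$$

By (3),
$$\mu_P(x,y)=\sum_{\epsilon,\epsilon'}\ \sum_\theta\theta_\alpha(x\epsilon)\overline{\theta'_\alpha(y\epsilon')},$$
where $(x,\epsilon)$ and $(y,\epsilon')$ are pointed. Let their types be $\sigma$ and $\tau$, obtained from conjugating elements $g$ and $h$ as in §3.2. By (7), the inner sum is $\mu_Q({}^gx_{p'},{}^hy_{p'})$ if $\sigma=\tau$, and is zero otherwise.

Put $\mathbf m=((\Delta P)\langle z_p\rangle,\epsilon,\epsilon')$. If $\sigma=\tau$, then $(g,h)$ conjugates $\mathbf m$ to $(\Delta Q,e_Q,e_Q')$. So $\mathbf m$ is a link, and the inner sum is $\mu_{\mathbf m}(z_{p'})$.

Conversely, suppose some $(g_1,h_1)$ conjugates $\mathbf m$ to a standard link. Then $c_{g_1}|_P=c_{h_1}|_P$ and ${}^{g_1}x_p={}^{h_1}y_p$. The types computed from $g_1$ and $h_1$ coincide, so $\sigma=\tau$. This proves (6).

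**Step 3: construction.** For a $p$-subgroup $R\le G\times H$ and $z\in N_{G\times H}(R)$, put
$$\chi_R(z)=\sum_{\mathbf l}\mu_{\mathbf l}(z),$$
summed over the $z$-stable links on $R$. This is a sum of induced characters, and the family is conjugation invariant.

The element $z_p$ stabilizes every link on $R\langle z_p\rangle$. So (6) and (L1) imply (1). Taking $z\in R$ shows that $R$ lies in the kernel of $\chi_R$.

By Lemma 2.1, the $\chi_R$ are the marks of an element $\gamma$. They vanish unless $R$ is twisted diagonal, so $\gamma\in T^\Delta(G,H)$. All Brauer pairs involved belong to $b$ and $b'$. Thus $b\gamma b'$ has the same marks, and $\gamma=b\gamma b'$.

**Step 4: orthogonality.** Expand (2) as a sum over pairs of links
$$(\Delta(U,\lambda\psi,V),e,e'),\qquad(\Delta(W,\psi,V),f,f').$$
For a fixed pair, $y$ ranges over a coset of $C_H(V)$, and the sum over $y$ vanishes unless $e'=f'$. In that case (L2) provides $g\in G$ with $\lambda=c_g$ and $e={}^gf$. So the mark of $\gamma\gamma^\circ$ at $R$ vanishes unless $R$ is conjugate to some $\Delta U$. The same is true of $kGb$.

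For $R=\Delta U$ we have $g\in C_G(U)$, so the two links coincide. Each $x$-stable $b$-Brauer pair $(U,e)$ is the left pair of $|H:C_H(V)|$ links. By orthonormality of the $\theta'_\alpha$, each of them contributes
$$|C_H(V)|\sum_\theta\tilde\theta(x)\overline{\tilde\theta(z)}$$
to the sum in (2). Here $\theta$ runs through the $x$-stable characters in $e$, and $\tilde\theta$ is any extension to $C_G(U)\langle x\rangle$.

After division by $|H|$, the total is the trace of $a\mapsto xaz^{-1}$ on $\bigoplus_e\mathbb CC_G(U)e$, the sum being over all $b$-Brauer pairs $(U,e)$. This is the mark of $kGb$, since $(kGb)(\Delta U)=kC_G(U)\mathrm{br}_U(b)$. Hence $\gamma\gamma^\circ=[kGb]$. By symmetry, $\gamma^\circ\gamma=[kHb']$. ∎

*Proof of the Corollary.* (a) Choose an automorphism of $\mathbb C$ that fixes roots of unity of $p$-power order and raises those of $p'$-order to the $q$-th power. It acts on block idempotents by $e\mapsto e^{(q)}$. This preserves inclusion of Brauer pairs, and hence the fusion system. Applying it to the maps $\rho$ gives admissible choices for $b^{(q)}$. By (5), the resulting table is the conjugate of the original table. By Lemmas 3.1 and 3.3, that table is fixed. Apply Proposition 4.1.

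(b) By Theorem A, it suffices to treat one class over $k$. Fix a member $b_0=b_0^{(q)}$. For each member $b=b^{(q)}$, choose an equivalence $\gamma_b=b\gamma_bb_0$. Then $\gamma_b^\circ\gamma_b^{(q)}$ is a self-equivalence of $b_0$, and there are only finitely many of these [BP2, Theorem 1.4].

If $b$ and $c$ give the same self-equivalence, then $\gamma_b\gamma_c^\circ$ is Frobenius invariant. Scalar extension sends the indecomposable $p$-permutation modules over $\mathbb F_q$ bijectively to the Frobenius orbit sums of those over $k$. So $\gamma_b\gamma_c^\circ$ descends to an equivalence over $\mathbb F_q$. ∎

## 5. Theorem B: constructing the equivalence

From now on $p=2$, and notation is independent of §§3–4. Let $\zeta$ generate $\mathbb F_4^\times$, which we also identify with the group of complex cube roots of unity.

Put $\Gamma=\mathrm{GL}_3(4)$ and $N=\mathrm{SL}_3(4)$. Let $Z\le N$ be the group of scalar matrices, with tautological character $\varepsilon$. Let
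$$F=\mathrm{A\Gamma L}_1(8)=W\rtimes(C_7\rtimes C_3),\qquad W\cong C_2^3,$$
and fix a surjection $\nu:F\to\mathbb F_4^\times$. Define
$$G=\{(g,f)\in\Gamma\times F:\det g=\nu(f)\},\qquad b_j=\frac13\sum_{z\in Z}\varepsilon(z)^{-j}z\quad(j=1,2).$$
Let $U\le N$ be the upper unitriangular group, and put $D=U\times W$.

Each $b_j$ is a block of $kN$ with defect group $U$ [Hu]. The group $\ker\nu$ has only one block, since $W$ is self-centralizing. So $b_j$ is a block of $N\times\ker\nu$ with defect group $D$. This normal subgroup of $G$ contains $C_G(D)=Z\times Z(D)$, so a unique block of $G$ covers $b_j$. As $b_j$ is central in $kG$, it is a block of $kG$ with defect group $D$. Clearly $b_2=b_1^{(2)}$.

**Lemma 5.1.** *There is $\omega=b_1\omega\in T(\Gamma)$ whose mark at every nontrivial $2$-subgroup is a linear character with values in $\langle\zeta\rangle$.*

*Proof.* Let $V=\mathbb F_4^3$. For a $2$-subgroup $P\ne1$, put $A_P=V^P$ and $B_P=[V,P]$. These subspaces are nonzero and proper. If $\dim B_P=1$ or $\dim A_P=2$, then $B_P\le A_P$. Otherwise $A_P<B_P$ is the unique $P$-stable complete flag.

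Call a $P$-stable flag $V_1<V_2$ *adapted* to $P$ if $A_P,B_P\in\{V_1,V_2\}$. An element stabilizing such a flag acts by scalars $a_1,a_2,a_3$ on $V_1$, $V_2/V_1$, $V/V_2$. Define
$$\lambda_P=a_2\,(a_1/a_2)^{2-\dim A_P}\,(a_3/a_2)^{\dim B_P-1}.\tag{8}$$
If $A_P\ne B_P$, the adapted flag is unique and $N_\Gamma(P)$-stable. If $A_P=B_P$ is a line, (8) is the scalar on that line. If $A_P=B_P$ is a plane, (8) is the scalar on $V/A_P$. In every case we obtain a linear character $\lambda_P$ of $N_\Gamma(P)/P$ extending $\varepsilon$. The family is conjugation invariant.

To check (1), let $u,s\in N_\Gamma(P)$ commute, with $u$ a $2$-element and $s$ of odd order. Put $Q=P\langle u\rangle$. We must show $\lambda_P(s)=\lambda_Q(s)$. We have $A_Q\le A_P$ and $B_P\le B_Q$, and we may assume that one inclusion is strict.

There is then an $s$-stable flag adapted to both $P$ and $Q$. It is $B_P<A_P$ if $(\dim A_P,\dim B_P)=(2,1)$, and $A_Q<B_Q$ otherwise.

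* If $A_Q<A_P$, then $u$ acts nontrivially on $V_2=A_P$. Since $s$ commutes with $u$, this forces $a_1(s)=a_2(s)$.
* If $B_P<B_Q$, then $u$ acts nontrivially on $V/V_1=V/B_P$. This forces $a_2(s)=a_3(s)$.

So (8) takes the same value for $P$ and $Q$. Apply Lemma 2.1(b) to the family indexed by $P\ne1$, and multiply the resulting element by $b_1$. ∎

By Lemma 2.1(a), $\omega\otimes\omega^*-[k]$ is a virtual projective module. By (1), $\chi_\omega(g)\in\langle\zeta\rangle$ for every $2$-singular $g$.

Let $\Theta=\mathrm{Irr}(N,b_1)$. Complex conjugation maps $\Theta$ onto $\mathrm{Irr}(N,b_2)$. For $\theta\in\Theta$, let $\Gamma_\theta\in\{N,\Gamma\}$ be its stabilizer, and choose an extension $\tilde\theta$ to $\Gamma_\theta$. The group
$$\Lambda=\{(g,h)\in\Gamma\times\Gamma:\det g=\det h\}$$
acts on $N$ by $n\mapsto gnh^{-1}$. The character of $\mathbb CNb_1$ is
$$\sum_{\theta:\ g\in\Gamma_\theta}\tilde\theta(g)\overline{\tilde\theta(h)}=\frac13\sum_{z\in Z}\varepsilon(z)^{-1}\,\#\{n\in N:zgnh^{-1}=n\}.\tag{9}$$
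It vanishes if exactly one of $g,h$ is $2$-regular. The same is true for $\mathbb CNb_2$.

**Lemma 5.2.** *Each $\bar\theta$ has an extension $\theta^\sharp$ to $\Gamma_\theta$ that agrees with $\chi_\omega\tilde\theta$ on $2$-singular elements.*

*Proof.* Let $g=us\in\Gamma$ have $2$-part $u\ne1$ and odd part $s$. Then $s$ has a repeated eigenvalue. So its eigenvalues are $a,a,c\in\mathbb F_4^\times$, and $\det g=c/a$.

If $g\in N$, then $s\in Z$. The element $u$ is $N$-conjugate to $u^{-1}$. This is clear for involutions, and the $U$-class of an element $u\in U$ of order $4$ is $uZ(U)$, which contains $u^{-1}$. Thus $\theta(u)$ is real, and
$$\bar\theta(g)=\varepsilon(s)^2\theta(u)=\chi_\omega(g)\theta(g).$$

It remains to treat $\Gamma_\theta=\Gamma$ and $g\notin N$. Then $g$ is conjugate to an element of $Zg_0^{\pm1}$, where
$$g_0=\begin{pmatrix}1&1&0\\0&1&0\\0&0&\zeta\end{pmatrix}.$$
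We have $|C_N(g_0)|=12$, and $g_0$ is not conjugate to $zg_0$ for $1\ne z\in Z$. So (9) gives
$$\sum_{\theta:\ \Gamma_\theta=\Gamma}|\tilde\theta(g_0)|^2=4.$$

Harish-Chandra induction of $\mathrm{id}\boxtimes1$ and $\mathrm{id}\boxtimes\mathrm{St}$ from $\mathrm{GL}_1(4)\times\mathrm{GL}_2(4)$ gives irreducible characters of $\Gamma$ of degrees $21$ and $84$ [S]. Both lie over $\varepsilon$. Summing over the two lines fixed by $g_0$, we find that their values at $g_0$ are $1+\zeta$ and $1$. These values are nonzero, so both characters restrict irreducibly to $N$. Each contributes $1$ to the sum.

Hence every term is at most $2$. Since $g_0$ has order $6$, we have $\tilde\theta(g_0)\in\mathbb Z[\zeta]$. So $\tilde\theta(g_0)$ is zero or a sixth root of unity, and it differs from its complex conjugate by a cube root of unity.

We can therefore choose $j$ such that $\theta^\sharp=\det^j\cdot\overline{\tilde\theta}$ agrees with $\chi_\omega\tilde\theta$ at $g_0$. Both are virtual characters lying over $\varepsilon^2$, so they agree on $Zg_0^{\pm1}$. ∎

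**Proposition 5.3.** *The blocks $kGb_2$ and $kGb_1$ are $2$-permutation equivalent.*

*Proof.* We work with $2$-permutation $k\Lambda$-modules that are projective over $kN$ on each side. They have duals and a product $\otimes_{kN}$, with action
$$(g,l)(m\otimes m')=(g,h)m\otimes(h,l)m'\qquad(h\in gN).$$
Since $|\Lambda:N\times N|=3$, projectivity can be tested on $N\times N$. So the projective modules form an ideal for this product.

The functor $\iota=\mathrm{Ind}_{\Delta\Gamma}^\Lambda$ sends $M$ to $M\otimes kN$, where $(g,h)$ acts on $M$ through $g$. It preserves products and duals. Put
$$\delta_0=\iota(\omega)b_1=b_2\iota(\omega).$$
Modulo projectives, $\delta_0\delta_0^\circ\equiv[kNb_2]$ and $\delta_0^\circ\delta_0\equiv[kNb_1]$. The character of $\delta_0$ is $\chi_\omega(g)$ times (9).

Define
$$\mu(g,h)=\sum_{\theta:\ g\in\Gamma_\theta}\theta^\sharp(g)\overline{\tilde\theta(h)}.$$
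This is a character of $\Lambda$, since each $\Gamma$-orbit in $\Theta$ contributes a character induced from $\Lambda\cap(\Gamma_\theta\times\Gamma_\theta)$.

By Lemma 5.2, $\mu$ agrees with $\chi_{\delta_0}$ when $g$ is $2$-singular. If $g$ is $2$-regular and $h$ is $2$-singular, then $\mu(g,h)$ is $\chi_\omega(h)$ times the character of $\mathbb CNb_2$. So both functions vanish there.

Thus $\mu-\chi_{\delta_0}$ vanishes on $2$-singular elements, and is the character of a unique virtual projective module. Adding this module to $\delta_0$ gives $\delta=b_2\delta b_1$ with character $\mu$.

The element $\delta\delta^\circ-[kNb_2]$ is virtual projective. Its character is zero, because
$$\frac1{|N|}\sum_{h\in gN}\mu(g,h)\overline{\mu(l,h)}=\sum_{\theta:\ g\in\Gamma_\theta}\theta^\sharp(g)\overline{\theta^\sharp(l)}.$$
So $\delta\delta^\circ=[kNb_2]$ in $T(\Lambda)$. Similarly, $\delta^\circ\delta=[kNb_1]$.

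Finally, inflate from $\Lambda$ to $\{(x,y)\in G\times G:xN=yN\}$ and induce to $G\times G$. This is the standard construction of a $G/N$-graded bimodule from its identity component [Ma, §2]. It preserves products, duals, the $2$-permutation property and one-sided projectivity, and it sends $kNb_j$ to $kGb_j$. The image of $\delta$ is the required equivalence. ∎

## 6. Theorem B: there is no splendid Rickard complex

The obstruction comes from the following relation, which coherence of marks does not impose.

**Lemma 6.1.** *Write $A_4=K\rtimes\langle\tau\rangle$, with $K$ a Klein four group. Let $B$ be a bounded complex of $2$-permutation $kA_4$-modules. If $B$ and $B(K)$ both have one-dimensional total homology, then $\tau$ acts on these homologies by the same scalar.*

*Proof.* Let the homologies lie in degrees $n_1,n_2$, with scalars $c_1,c_2$. Choose $1\ne v\in K$ and put
$$x=\sum_{j=0}^2\zeta^{-j}\tau^jv\tau^{-j}.$$
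Then $x^2=0$ and $\tau x\tau^{-1}=\zeta x$. For every proper subgroup $Q<K$, the module $k[K/Q]$ is free over $k[x]/(x^2)$. So for a permutation $kK$-module $M$, the inclusion $M^K\subseteq\ker x$ induces a natural isomorphism $M(K)\cong\ker x/xM$.

Let $k_j$ be the one-dimensional module on which $\tau$ acts by $\zeta^j$. Form the $\tau$-equivariant double complex with terms $B_n\otimes k_j$, for $j\in\mathbb Z$, whose second differential is
$$x:B_n\otimes k_j\to B_n\otimes k_{j-1}.$$
Both spectral sequences converge, since $B$ is bounded.

Taking the homology of $B$ first, we find that the total homology in degree $0$ is one-dimensional, with $\tau$ acting by $c_1\zeta^{-n_1}$. Taking $x$-homology first gives $c_2\zeta^{-n_2}$. Hence $c_1/c_2=\zeta^{n_1-n_2}$.

The same argument with $\zeta^{-1}$ in place of $\zeta$ gives $c_1/c_2=\zeta^{n_2-n_1}$. So $(c_1/c_2)^2=1$, and $c_1=c_2$ in characteristic $2$. ∎

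Suppose that $C$ is a splendid Rickard complex of $(kGb_2,kGb_1)$-bimodules. A *$C$-Brauer pair* is a Brauer pair $(S,e\otimes f^*)$ of $G\times G$ such that $eC(S)f$ is not contractible. We use the following results of Breland and Miller [BM, Theorem 1.1 and §8], which extend work of Rickard, Puig and [BP2].

* The $C$-Brauer pairs are closed under conjugation and passage to subpairs, and the maximal ones are conjugate.
* A maximal one is the graph of an isomorphism between defect groups that identifies the corresponding fusion systems.
* At every $C$-Brauer pair, $eC(S)f$ is a Rickard complex between the two centralizer blocks.

**Step 1: the isomorphism of defect groups.** Let $U_1,U_2\le U$ be defined by the vanishing of the $(2,3)$-entry and the $(1,2)$-entry respectively. Put $R_i=U_i\times W$. Every involution of $D$ lies in $R_1\cup R_2$, so $R_1,R_2$ are the maximal elementary abelian subgroups of $D$.

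For $P\in\{D,R_1,R_2\}$ we have $C_G(P)=Z\times Z(P)$. So $(P,b_j)$ is the only $b_j$-Brauer pair on $P$, and its automorphism group in the fusion system is $\mathrm{Aut}_G(P)$. Consequently there is $\phi\in\mathrm{Aut}(D)$ that carries $\mathrm{Aut}_G(P)$ to $\mathrm{Aut}_G(\phi P)$ and such that
$$\Delta_P=\{(\phi(x),x):x\in P\}$$
supports a $C$-Brauer pair, for each of these three subgroups.

Consider the automorphism of $\Gamma$ that squares the entries, takes the inverse transpose and reverses the basis. It fixes $Z$ pointwise, preserves determinants, and exchanges $U_1$ and $U_2$. Together with the identity of $F$, it defines an automorphism of $G$ fixing $b_1$. Twisting $C$ by it if necessary, we may assume that $\phi(R_i)=R_i$.

Let $T\le\Gamma$ be the diagonal torus. The image $E$ of $G\cap(T\times(C_7\rtimes C_3))$ in $\mathrm{Aut}(D)$ is a complement to $\mathrm{Inn}(D)$ in $\mathrm{Aut}_G(D)$, and $E\cong C_7\rtimes(T/Z)$. By Schur–Zassenhaus, we may change $\phi$ by an inner automorphism so that it normalizes $E$.

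The group $E/C_7\cong C_3^2$ acts on $D/R_2$, $D/R_1$ and $[D,D]$ through the characters $a_1/a_2$, $a_2/a_3$ and $a_1/a_3$. So $\phi$ preserves their three distinct kernels, and therefore acts on $E/C_7$ as a scalar $\pm1$.

Since $\mathrm{Aut}(C_7)$ is abelian, every automorphism of $E$ preserves the conjugation homomorphism $E\to\mathrm{Aut}(C_7)$. Its image has order $3$, so the scalar is $+1$. It follows that $\phi$ centralizes $Z(E)=(T\cap N)/Z$, which embeds in $E/C_7$. Thus
$$(t,t)\in Y_P:=N_{G\times G}(\Delta_P)\qquad(t\in T\cap N,\ P\in\{D,R_1,R_2\}).$$

**Step 2: three linear characters.** The algebras $kC_G(P)b_j\cong kZ(P)$ are local. A tilting complex over a local algebra is homotopy equivalent to a shifted free module [RZ]. So as a complex of right $kZ(P)$-modules, $C(\Delta_P)$ is homotopy equivalent to a shifted free module of rank one. Hence
$$\bar C_P=C(\Delta_P)\otimes_{kZ(P)}k$$
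has one-dimensional total homology. Let $\eta_P:Y_P\to k^\times$ be the character of this homology. The group $Z$ acts by $\varepsilon^2$ on the left and by $\varepsilon$ on the right, so
$$\eta_P(z,z)=\varepsilon(z)\qquad(z\in Z).\tag{10}$$

Put
$$t_1=\mathrm{diag}(1,\zeta,\zeta^2),\qquad t_2=\zeta t_1=\mathrm{diag}(\zeta,\zeta^2,1).$$
The last term of the derived series of $N_G(R_i)$ is $L_i=U_i\rtimes\mathrm{SL}_2(4)$, and it contains $t_i$. The group $Y_{R_i}$ projects onto $N_G(R_i)$ in both coordinates. So the last term of its derived series contains an element $(y,t_i)$ with $y\in L_i$.

Then $yt_i^{-1}\in C_G(R_i)\cap L_i=U_i$. A homomorphism to $k^\times$ kills perfect subgroups and $2$-elements. Therefore
$$\eta_{R_i}(t_i,t_i)=1.\tag{11}$$

**Step 3: comparing the characters.** Fix $i$, and put $R=R_i$ and $\tau=(t_i,t_i)$. The element $\tau$ has order $3$ and acts nontrivially on $K=\Delta_D/\Delta_R\cong C_2^2$. So $\bar C_R$ is a complex of $2$-permutation modules for $K\rtimes\langle\tau\rangle\cong A_4$. We claim that the natural $\tau$-equivariant map $\bar C_D\to\bar C_R(K)$ is a quasi-isomorphism.

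Let $\Pi=\Delta_D(1\times R)$. Let $S$ run through representatives of the $(1\times R)$-classes of complements to $1\times R$ in $\Pi$ that contain $\Delta_R$. Mapping fixed points to coinvariants gives a natural chain map
$$\bigoplus_S C(S)\otimes_{kZ(D)}k\longrightarrow\bar C_R(K).\tag{12}$$

To see that (12) is an isomorphism, choose a $\Pi$-stable basis of a term of $C(\Delta_R)$. The group $1\times R$ acts freely on it. A $(1\times R)$-orbit is $\Pi$-stable exactly when the stabilizers of its points are such complements. The points of that orbit with a given stabilizer $S$ form one orbit under $C_{1\times R}(S)=1\times Z(D)$. So (12) is a bijection on bases.

Suppose that the summand indexed by $S$ is not acyclic. Since $|S|=|D|$, the group $S$ supports a maximal $C$-Brauer pair. As $S\le D\times D$, it is conjugate to $\Delta_D$ under $N_G(D)\times N_G(D)$. Since $\phi$ normalizes $\mathrm{Aut}_G(D)$, we can write $S={}^{(1,h)}\Delta_D$.

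The inclusion $\Delta_R\le S$ forces $h\in C_G(R)=Z\times R$. So $S$ represents the class of $\Delta_D$, which proves the claim.

Lemma 6.1 and (11) now give $\eta_D(t_i,t_i)=1$ for $i=1,2$. But $t_2=\zeta t_1$, so (10) gives
$$1=\eta_D(t_2,t_2)=\zeta\,\eta_D(t_1,t_1)=\zeta.$$
This is a contradiction. Together with Proposition 5.3, it proves Theorem B. ∎

## References

* [BC] R. Boltje, R. Carman, *The orthogonal unit group of the trivial source ring* (2022), Theorem A; restated in [Mc1, Theorem 6.1].
* [BM] J. V. Breland, S. K. Miller, *Brauer pairs for splendid Rickard equivalences*, arXiv:2312.10258.
* [BP1] R. Boltje, P. Perepelitsky, *Orthogonal units of the bifree double Burnside ring*, arXiv preprint, 2013.
* [BP2] R. Boltje, P. Perepelitsky, *$p$-permutation equivalences between blocks of group algebras*, arXiv:2007.09253.
* [Br] R. Brauer, *Defect groups in the theory of representations of finite groups*, Illinois J. Math. 13 (1969).
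* [BX] R. Boltje, B. Xu, *On $p$-permutation equivalences: between Rickard equivalences and isotypies*, Trans. Amer. Math. Soc. 360 (2008).
* [BY] S. Bouc, D. Yılmaz, *Diagonal $p$-permutation functors, semisimplicity, and functorial equivalence of blocks*, Adv. Math. 411 (2022), 108799.
* [H] X. Huang, *Morita equivalent blocks with an endotrivial source that are not globally isotypic*, arXiv:2608.31083.
* [Hu] J. E. Humphreys, *Defect groups for finite groups of Lie type*, Math. Z. 119 (1971).
* [K] R. Kessar, *On isotypies between Galois conjugate blocks*, in *Buildings, Finite Geometries and Groups*, Springer, 2012.
* [L] M. Linckelmann, *The Block Theory of Finite Group Algebras*, I and II, Cambridge University Press, 2018.
* [Ma] A. Marcus, *On equivalences between blocks of group algebras: reduction to the simple components*, J. Algebra 184 (1996).
* [Mc1] J. R. McHugh, *Coherence conditions for the characters of trivial source modules and strong isotypies*, arXiv:2310.10880.
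* [Mc2] J. R. McHugh, *Isotypic blocks of finite group algebras that are not $p$-permutation equivalent*, arXiv:2506.03446.
* [Mi] S. K. Miller, *Endotrivial complexes*, arXiv:2309.12138.
* [MM] N. Mazza, S. K. Miller, *The Euler characteristic of an endotrivial complex*, arXiv:2508.07404.
* [P] S. Park, *The gluing problem for some block fusion systems*, J. Algebra 323 (2010).
* [R1] *Maximal defect $2$-blocks with dihedral defect groups up to splendid Morita equivalence*, arXiv:2611.22560.
* [R2] *$2$-blocks with defect group of rank $2$*, arXiv:2611.15332.
* [RZ] R. Rouquier, A. Zimmermann, *Picard groups for derived module categories*, Proc. London Math. Soc. 87 (2003).
* [S] R. Steinberg, *The representations of $\mathrm{GL}(3,q)$, $\mathrm{GL}(4,q)$, $\mathrm{PGL}(3,q)$, and $\mathrm{PGL}(4,q)$*, Canad. J. Math. 3 (1951).
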